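\documentclass[11pt]{amsart}
\usepackage[a4paper]{geometry}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lm}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{eg}[thm]{Example}
\numberwithin{equation}{section}

\newcommand{\A}{\mathbf{A}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\SO}{\mathrm{SO}}
\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Ind}{\mathrm{Ind}}
\newcommand{\re}{\mathrm{Re}\,}
\newcommand{\s}{\mathbf{s}}
\newcommand{\g}{\mathbf{g}}
\newcommand{\V}{\mathsf{V}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\ev}{\mathsf{ev}}
\newcommand{\bl}{\boldsymbol{\lambda}}
\newcommand{\ang}[1]{\langle #1\rangle}

\begin{document}

\title[Level--rank duality for theta representations]{Level--rank duality for theta representations of symplectic and orthogonal covering groups}
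\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary 11F70; Secondary 11F27, 11F30}
\keywords{Covering groups, theta representations, Whittaker coefficients, Gauss sums, level--rank duality}

\begin{abstract}
When a theta representation of a covering group is not distinguished, local representation theory does not determine its Whittaker coefficients. We prove that over a number field these coefficients satisfy a duality between groups of different ranks. It pairs the $n$-fold cover of $\Sp_{2r}$ with that of $\SO_{n-2r}$ for odd $n$, and with that of $\SO_{n/2+1-2r}$ for $n$ twice an odd number. For $4\mid n$ it pairs two odd orthogonal groups. The coefficients are indexed by a partition at each prime. The duality transposes each partition and multiplies by Gauss sums indexed by its hook lengths. The smallest case in twice odd degree is the sextic relation conjectured by Chinta, Friedberg and Hoffstein. We also show that these theta representations are globally generic, and that their coefficients satisfy no linear relations at the good primes other than the local ones.
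\end{abstract}
\maketitle

\section{Introduction and main results}

\subsection{Introduction}
Let $F$ be a number field with enough roots of unity, and let $\overline G$ be an $n$-fold Brylinski--Deligne cover \cite{BD} of a split group over $F$. The theta representation of $\overline G$ is spanned by residues of Borel Eisenstein series. The basic problem about it, which goes back to Kubota, is to understand its Whittaker--Fourier coefficients.

The problem has a local part and a global part. At places prime to $n$, the local Whittaker functionals were described by Kazhdan and Patterson \cite{KP} for $\GL_r$ and by Gao \cite{Ga} in general. If they are unique, the representation is called distinguished, and its coefficients are products of Gauss sums. Gao showed that for symplectic and odd spin groups this happens for only a few degrees in each rank. In the other generic cases, the global Whittaker functional is an unknown linear form on an infinite tensor product. Its values are residues of Dirichlet series with no Euler product.

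Several relations among these values have been conjectured. Patterson \cite{Pa} had identified the Mellin transform of the cubic theta function with a Fourier coefficient of an Eisenstein series. Similar identities were proposed by him for the quartic theta function (see \cite{EP}), by Bump and Hoffstein \cite{BH} for general linear groups (see also \cite{Su}), and by Chinta, Friedberg and Hoffstein \cite{CFH} for the sextic theta function. The last was proved over rational function fields in \cite{CFH} and tested numerically in \cite{BrH}.

The closest earlier work is that of Friedberg and Ginzburg \cite{FG1,FG2}. They obtain the quartic and sextic relations, at a set of primes of positive density, for certain descents which they conjecture to be the theta functions. They also predict that each of the two conjectures begins a series of relations between automorphic forms on different covers.

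In this paper we prove such a series of relations for the theta representations themselves, with both ranks arbitrary. The pattern is that of level--rank duality in conformal field theory and for quantum groups \cite{MNRS,BB,ORS}. We were guided by Lysenko's comparison of metaplectic Whittaker coefficients with conformal blocks \cite{Ly}, although the proofs use neither theory. The distinguished representations of \cite{Ga} are the starting point of an induction. Each step compares a Mellin transform with an Eisenstein series, following the idea of \cite{Pa,BH}.

\subsection{Main results}
Let $n\ge 3$, assume $\mu_{2n}\subseteq F^\times$, and put $\ell=n/\gcd(n,2)$. We consider the following pairs of split groups, of ranks $r$ and $k$ with $r+k=m$. The number $d$ is used in \eqref{hook}.
\[
\begin{array}{c|c|c|c|c|c}
\text{type} & n & G_r & G_k^* & m & d\\ \hline
\mathrm{I} & \text{odd} & \Sp_{2r} & \SO_{2k+1} & (\ell-1)/2 & 1\\
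\mathrm{II} & 2 \bmod 4 & \Sp_{2r} & \SO_{2k} & (\ell+1)/2 & 1/2\\
\mathrm{III} & 0 \bmod 4 & \SO_{2r+1} & \SO_{2k+1} & \ell/2-1 & 2
\end{array}
\]
Here $r\ge 0$ and $k\ge k_0$, where $k_0=1$ in type II and $k_0=0$ otherwise. Let $\Theta_r$ and $\Theta_k^*$ be the theta representations of the $n$-fold covers of $G_r$ and $G_k^*$ defined in \S2. The group $\mu_n$ acts on them by mutually inverse characters.

Fix a nontrivial character $\psi$ of $F\backslash\A$. A finite place is \emph{good} if it is prime to $2n$ and $\psi$ is unramified there. Let $S$ be a finite set containing all other places. For finite $v$, let $\V_v(\Theta)$ be the space of $\psi$-coinvariants of $\Theta_v$, which is dual to the space of Whittaker functionals. Let $\V_S(\Theta)$ be the tensor product of these spaces over the finite places of $S$.

Let $x\in\V_S(\Theta_r)$, and let $\bl=(\lambda_v)_{v\notin S}$ be a family of dominant cocharacters, almost all zero. We write $\W_r(x;\bl)$ for the global Whittaker coefficient of a vector with class $x$ at $S$ and component $\delta_B^{-1/2}(\varpi_v^{\lambda_v})\,\varpi_v^{\lambda_v}\theta_v^0$ at $v\notin S$. Here $\varpi_v$ is a uniformizer and $\theta_v^0$ is the spherical vector. Define $\W_k^*$ in the same way. For $\SO_{2k}$, a partition $\mu$ with exactly $k$ parts stands for the sum over the two cocharacters $(\mu_1,\dots,\mu_{k-1},\pm\mu_k)$.

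Let $\cP(r,k)$ be the set of partitions with at most $r$ parts, each at most $k$. The local relations of \cite{Ga} reduce every coefficient of $\Theta_r$ to one with all $\lambda_v\in\cP(r,k)$. Transposition $\lambda\mapsto\lambda^t$ maps $\cP(r,k)$ to $\cP(k,r)$. At a good place with residue field of order $q$ and Hilbert symbol $(\ ,\ )$ of order $n$, put
\begin{equation}\label{hook}
\g(j)=q^{-1/2}\sum_{u\in(O/\varpi)^\times}(\varpi,u)^j\,\psi(u/\varpi),\qquad
\Gamma_v(\lambda)=\prod_{\square\in\lambda}(\varpi,d)^2\,\g(-2h(\square)),
\end{equation}
where $h(\square)$ is the hook length.

\begin{thm}\label{T:dual}
There is a linear map $\iota:\V_S(\Theta_r)\to\V_S(\Theta_k^*)$ such that
\begin{equation}\label{main}
\W_r(x;\bl)=\prod_{v\notin S}\Gamma_v(\lambda_v)\cdot\W_k^*(\iota x;\bl^t)
\end{equation}
for all $x$ and all families $\bl$ with $\lambda_v\in\cP(r,k)$. The two sides do not vanish identically. In types {\rm I} and {\rm III} the map $\iota$ is surjective.
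\end{thm}

The spaces $\V_S$ have finite dimension and $\iota$ does not depend on $\bl$. So all coefficients of $\Theta_r$ are determined by those of $\Theta_k^*$ and finitely many constants from the bad places. In types I and III the converse holds too. For $n=6$ and $r=k=1$ the second group is a torus, and we obtain the relation of Chinta, Friedberg and Hoffstein (Example \ref{E:six}).

Our second result is a global counterpart of the dimension formulas in \cite{Ga}.

\begin{thm}\label{T:indep}
\begin{enumerate}
\item[(i)] The representations $\Theta_r$ and $\Theta_k^*$ are globally $\psi$-generic.
\item[(ii)] Let $\Sigma$ be a finite set of places disjoint from $S$. Fixing $(\lambda_v)_{v\in\Sigma}\in\cP(r,k)^\Sigma$ in $\W_r(x;\bl)$ gives $\binom{m}{r}^{|\Sigma|}$ functions of the remaining variables. They are linearly independent. In particular, $\W_r$ is not factorizable when $r,k\ge1$.
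\item[(iii)] One has $\dim\V_v(\Theta_m^*)=1$ at every finite place, including those dividing $n$.
\end{enumerate}
\end{thm}

Part (i) contains the genericity assertion of \cite[Conjecture 1]{FG2}. The duality also explains several numbers in \cite{Ga}. The distinguished cases $n=2r+1$ for $\Sp_{2r}$, and $\ell=2r+1,2r+2$ for $\SO_{2r+1}$, have a partner of rank zero. The dimension $r+1$ found there for $n=4r+2$ corresponds to the partner $\SO_2$.

We do not treat symplectic or even orthogonal groups when $4\mid n$, which is where the quartic conjecture belongs. Nor do we compute $\iota$ at the bad places.

In \S2 we fix the representations. Section 3 contains two unramified identities. In \S4 we compute the residue of a Mellin transform of $\Theta_k^*$ and prove a nonvanishing statement. The induction is carried out in \S5.

\section{Basic set-ups}

\subsection{The covering groups}
Let $G$ be one of the groups above, of rank $r$, with Borel subgroup $B=TN$. Identify its cocharacter lattice with $\Z^r=\bigoplus\Z e_i$. We use the cover attached in \cite{GG} to the bisector $y\cdot y'$ and the trivial homomorphism on the coroot lattice. It splits over $G(F)$, over unipotent subgroups, and over $G(O_v)$ at good places. We omit these splittings from the notation, and induced representations are always representations of the covers.

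Identify $\mu_n$ with a subgroup of $\C^\times$. There is a section $\s$ over $T$ such that
\[
\s(y(a))\,\s(y'(b))=(a,b)^{y\cdot y'}\,\s(y(a)y'(b)).
\]
It agrees with the splittings on $T(F)$ and $T(O_v)$. Since $-1$ is an $n$-th power, we have $(a,a)=1$. The formulas of \cite[\S2.1]{Ga} then show that the Weyl group acts on the elements $\s(t)$ by signed permutations of the coordinates of $t$.

A star on any object means that it belongs to $G_k^*$, and that the Hilbert symbol is replaced by its inverse. Statements made for $G$ apply to both families.

Let $n_\alpha=n/\gcd(n,\alpha^\vee\cdot\alpha^\vee)$, and put
\[
\rho=\tfrac12\sum_{\alpha>0}\alpha^\vee,\qquad \nu=\tfrac12\sum_{\alpha>0}\alpha/n_\alpha .
\]
The coordinates of $\rho$ and of $\ell\nu$ decrease in steps of $1$. The first ones are as follows.
\[
\begin{array}{c|cc|cc}
 & \rho_1 & \ell\nu_1 & \rho_1^* & \ell\nu_1^*\\ \hline
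\mathrm{I} & r-\frac12 & r & k & k-\frac12\\
\mathrm{II} & r-\frac12 & r-\frac12 & k-1 & k-1\\
\mathrm{III} & r & r & k & k
\end{array}
\]

Let $P=MU$ be the standard parabolic subgroup with $M=\GL_1\times G_{r-1}$. The covers of the two factors commute. Let $w$ be a Chevalley representative of the Weyl element sending $e_1$ to $-e_1$ and fixing the other $e_i$, except that for $\SO_{2r}$ it also negates $e_r$. We adjust $w$ by an element of $T$ with entries $\pm1$, so that it preserves the Whittaker character of $N_M=N\cap M$.

\subsection{Theta representations}
The center of the cover of $\GL_1(F_v)$ lies over $F_v^{\times\ell}$. Consider its genuine character which sends $\s(a^\ell)$ to the Weil index $\gamma_\psi(a)$ in type II, and to $1$ otherwise. Let $\cS_v$ be the irreducible representation with this central character. The product $\cS=\bigotimes_v\cS_v$ has a unique automorphic realization \cite{KP,We}. We write $\ev:\cS\to\C$ for evaluation at $1$.

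Put $I(\mu)=\Ind_B^G(\cS|\cdot|^{\mu_1}\otimes\dots\otimes\cS|\cdot|^{\mu_r})$, with normalized induction. The number $n_\alpha\ang{\nu,\alpha^\vee}$ equals $1$ for simple roots and exceeds $1$ for the other positive roots. The multi-residues at $\mu=\nu$ of the Borel Eisenstein series span the theta representation $\Theta_r$. For $\SO_2$ we set $\Theta_1^*=\cS^*$, and in rank zero $\Theta_0=\C$. We use the following standard facts (see \cite{KP,MW}, \cite[\S3]{FG1} and \cite[\S2]{FG2}).

\begin{itemize}
\item[(T1)] $\Theta_r=\bigotimes_v\Theta_{r,v}$ is irreducible, and $\Theta_{r,v}$ is the Langlands quotient of $I_v(\nu)$.
\item[(T2)] The Eisenstein series on $\Ind_P^G(\cS|\cdot|^s\otimes\Theta_{r-1})$ have at most a simple pole at $s=\nu_1$. Their residues span $\Theta_r$.
\item[(T3)] The constant term along $P$ gives an embedding $\theta\mapsto h_\theta$ of $\Theta_r$ into $\Ind_P^G(\cS|\cdot|^{-\nu_1}\otimes\Theta_{r-1})$.
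\end{itemize}

All archimedean places are complex. In our range of ranks $0<\ang{\nu,\alpha^\vee}<1$ for $\alpha>0$, so $I_v(\nu)$ is irreducible there and has a unique Whittaker functional. At these places we take $\V_v=\C$.

\subsection{Conventions and notations}
We write $[\theta]$ for the class of a vector in $\V_v$. The global Whittaker coefficient is a linear form $\W_r$ on $\bigotimes_v\V_v(\Theta_r)$. Tensor factors that are not displayed are spherical.

At a finite place, the Jacquet integral
\[
J_s(h)=\int_U[h(wu)]\,\psi^{-1}(u)\,du
\]
identifies $\V_v(\Ind_P^G(\cS_v|\cdot|^s\otimes\Theta_{r-1,v}))$ with $\cS_v\otimes\V_v(\Theta_{r-1})$. The first space is spanned by the classes of sections supported in $PwU$. This is the heredity of Whittaker models, whose proof by Bruhat theory is the same for covers (cf.\ \cite{Ba}). By (T3) and exactness of $\V_v$, the map
\[
J=J_{-\nu_1}:\V_v(\Theta_r)\longrightarrow\cS_v\otimes\V_v(\Theta_{r-1})
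\]
is injective.

The automorphism $t\mapsto t^w$, $\s(a)\mapsto\s(a^{-1})$, preserves $\cS^*$. Therefore
\[
\beta(\xi^*,\xi)=\int_{F^\times\backslash\A^1}\ev^*(t^w\xi^*)\,\ev(t\xi)\,dt
\]
is a nondegenerate pairing between $\cS^*$ and $\cS$. It is a product of local pairings. Applying it to the first factor of $Jx$, we define
\[
\partial_v:\cS_v\otimes\V_v(\Theta_k^*)\to\V_v(\Theta_{k-1}^*),\qquad \partial_v(\xi\otimes x)=\beta_v(Jx,\xi).
\]

In type II, the outer automorphism $e_k\mapsto-e_k$ of $\SO_{2k}$ lifts to the cover and induces an involution $\sigma=\bigotimes\sigma_v$ of $\Theta_k^*$. We normalize $\sigma_v$ to fix the spherical vector at good and archimedean places. Then $\W_k^*\circ\sigma=\W_k^*$. For $k\ge2$ the automorphism preserves $P$, $w$ and $\psi$, so $\sigma$ commutes with $\partial$. In types I and III we put $\sigma=1$.

\section{Unramified computations}

In this section $v$ is good and is dropped from the notation. Let $\xi_0\in\cS$ be spherical and put $\xi_c=\s(\varpi^c)\xi_0$. Then $\xi_{c+\ell}=\omega\xi_c$, where $\omega=1$ in types I and III, and $\omega=\gamma_\psi(\varpi)=\g(\ell)=\pm1$ in type II (cf.\ \cite[Lemma 4.3]{Ga}). We have $\beta(\xi^*_{-c},\xi_c)=1$, and $\beta(\xi^*_{c'},\xi_c)=0$ if $\ell\nmid c+c'$. Put
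\[
\gamma(j)=\g(2j),\qquad \eta=(\varpi,d)^2 .
\]
The function $\gamma$ on $\Z$ has period $\ell$, and $\gamma(j)\gamma(-j)=1$ for $\ell\nmid j$.

\subsection{Jacquet integrals}
Let $\lambda$ be dominant and $x=\lambda+\rho$. In a spherical representation, let $[x]$ be the class of $\delta_B^{-1/2}(\varpi^\lambda)\s(\varpi^\lambda)$ applied to the spherical vector.

Let $\cA$ be the set of coordinates of $\rho$ for the group of rank $m$. Thus
\[
\cA=\{\tfrac12,\dots,\tfrac{\ell}{2}-1\},\qquad\{\tfrac12,\dots,\tfrac\ell2\},\qquad\{1,\dots,\tfrac\ell2-1\}
\]
in types I, II and III, and in each type $\cA^*=\frac\ell2-\cA$. For $A\subseteq\cA$ with $|A|=r$, let $[A]$ be the sum of the $[x]$ over dominant $x$ with $\{|x_1|,\dots,|x_r|\}=A$. There are two such $x$ for an even orthogonal group with $0\notin A$, and otherwise one.

Put $\kappa(y)=\g(2y)$, $\g(4y)$ or $1$, according as $G$ is symplectic, odd orthogonal or even orthogonal. For $A'\subseteq\cA$ and $|y|\notin A'$, define
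\[
C(y,A')=\kappa(y)^{[y>0]}\prod_{a\in\pm A',\ a<y}\gamma(y-a),\qquad
C^\natural(y,A')=\kappa(y)\prod_{a\in\pm A'}\gamma(y-a).
\]
The exponent $[y>0]$ is $1$ for $y>0$ and $0$ otherwise. In these products $0$ is counted twice if it belongs to $A'$. Let $e(y,A')$ be the number of Gauss sums in $C(y,A')$. Note that
\begin{equation}\label{flip}
C(y,A')=C^\natural(y,A')\,C(-y,A')\qquad(y\ge0).
\end{equation}

\begin{lm}\label{L:J}
In $\Ind_P^G(\cS|\cdot|^s\otimes\Theta_{r-1})$ we have
\[
J_s[A]=\sum_{y\in A\cup-A}q^{-e(y,A')/2}\,C(y,A')\,q^{-s(y+\rho_1)}\,\xi_{y+\rho_1}\otimes[A'],\qquad A'=A\setminus\{|y|\}.
\]
\end{lm}

\begin{proof}
Let $J_B$ be the Jacquet integral on $I(\mu)$. Let $\mathbf e^z$ be the translate by $\s(\varpi^{z+\rho})$ of the spherical vector of the inducing representation. In rank one, split the integral according to the valuation and use
\[
\s(\alpha^\vee(\varpi^ju^{-1}))=(\varpi,u)^{j\alpha^\vee\cdot\alpha^\vee}\s(\alpha^\vee(\varpi^j))\,\s(\alpha^\vee(u^{-1})).
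\]
This gives
\begin{equation}\label{rk1}
J_B[x]=\mathbf e^{w_\alpha x}+(1-q^{-1})\sum_{0<j<\ang{x,\alpha},\ n_\alpha\mid j}\mathbf e^{w_\alpha x+j\alpha^\vee}+q^{-1/2}\g(2x\cdot\alpha^\vee)\,\mathbf e^x .
\end{equation}
Let $\mathcal T_\alpha$ send $\mathbf e^{w_\alpha x}$ to the sum of the last two terms. In any rank, $J_B[x]=\sum_u\mathcal T_u(\mathbf e^{w_0x})$, where $u$ runs over the Weyl group and $\mathcal T_u$ is the composite of the $\mathcal T_\alpha$ along a reduced word. This is the main theorem of \cite{PP}; see \cite{BBBG} for reductive groups.

For the $x$ occurring in $[A]$ we have $0<\ang{x,\alpha}\le n_\alpha$ for all $\alpha>0$. The middle term of \eqref{rk1} therefore never occurs, and we get the stable formula of \cite{BBF}:
\begin{equation}\label{stable}
J_B[x]=\sum_{z}\ \prod_{\alpha>0,\ \ang{z,\alpha}>0}\big(q^{-1/2}\g(2z\cdot\alpha^\vee)\big)\ \mathbf e^z ,
\end{equation}
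where $z$ runs over the Weyl orbit of $x$.

Embed $\Theta_{r-1}$ in a principal series by (T3). Then $J_B$ is the composite of $J_s$ with the Jacquet integral of $M$, which is injective on $\cS\otimes\V(\Theta_{r-1})$. Group the terms of \eqref{stable} according to $y=z_1$. The roots in $U$ contribute $q^{-e(y,A')/2}C(y,A')$, and what remains is \eqref{stable} for $M$.
\end{proof}

Next we recall the local relations.

\begin{lm}\label{L:rel}
The function $x\mapsto[x]\in\V(\Theta_r)$ extends to $\rho+\Z^r$ with the following properties. Put
\[
\ang{x}=q^{-\frac12\sum_{\alpha>0}\lfloor\ang{x,\alpha}/n_\alpha\rfloor}\,[x].
\]
Then $\ang{x+\ell e_i}=\omega\ang x$. If $n_\alpha\mid\ang{x,\alpha}$ for some root $\alpha$, then $\ang x=0$. Otherwise $\ang x=\g(2x\cdot\alpha^\vee)\ang{w_\alpha x}$ for every simple root $\alpha$.
\end{lm}

\begin{proof}
The representation $\Theta_r$ has a single Iwahori-fixed line. So its spherical vector is a multiple of the image of the Iwahori-fixed section of $I(\nu)$ supported in the open cell. It follows that $[x]$ is a constant multiple of the image of $\mathbf e^{w_0x}$ under $\V(I(\nu))\to\V(\Theta_r)$, as in \cite[\S I.4]{KP}. This defines the extension and gives its periodicity.

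By \cite[Corollary 3.7]{Ga}, $[w_\alpha x]$ is a multiple of $[x]$, with a factor that depends only on the rank one subgroup. We read off the factor in our normalization from \eqref{rk1} for $I(-\nu)$, where $\mathbf e^{z+n_\alpha\alpha^\vee}=q\,\mathbf e^z$. That formula gives $0$ if $n_\alpha\mid\ang{x,\alpha}$. Otherwise, with $f=\lfloor\ang{x,\alpha}/n_\alpha\rfloor$, it gives
\[
J_B\ang x=q^{f/2}\,\mathbf e^{w_\alpha x}+q^{-(f+1)/2}\,\g(2x\cdot\alpha^\vee)\,\mathbf e^x .
\]
Replacing $x$ by $w_\alpha x$ divides the right side by $\g(2x\cdot\alpha^\vee)$.
\end{proof}

Consequently $\V(\Theta_r)$ is spanned by the $[A]$. For the groups $G_k^*$, the terms of \eqref{stable} are distinct modulo $\ell\Z^k$, within each orbit and across the orbits in question. So the $[B]$, for $B\subseteq\cA^*$ with $|B|=k$, form a basis of the $\sigma$-invariants in $\V(\Theta_k^*)$.

\subsection{An identity of Gauss sums}
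Taking the coordinates of $\lambda+\rho$ identifies $\cP(r,k)$ with the set of $r$-element subsets $A\subseteq\cA$. The hook lengths of $\lambda$ are the positive differences $a-a'$ with $a\in A$ and $a'\in\cA\setminus A$. The transpose of $\lambda$ corresponds to
\[
A^*=\tfrac\ell2-(\cA\setminus A).
\]
We write $\Gamma(A)=\Gamma_v(\lambda)$.

From now on $r+k=m$ and $k>k_0$. The symbol $\rho_1$ refers to $G_{r+1}$, while $\rho^*$ and $\nu^*$ refer to $G_k^*$. Let $s_0$ be the first coordinate of $\nu$ for $G_{r+1}$. The table in \S2.1 gives
\begin{equation}\label{num}
\rho_1+\rho_1^*=\tfrac\ell2,\qquad s_0+\nu_1^*=\tfrac12,\qquad 0<s_0<\tfrac12 .
\end{equation}

\begin{lm}\label{L:G}
Let $|A|=r+1$ and $a\in A$. Put $A'=A\setminus\{a\}$ and $b=\frac\ell2-a$, so that $A'^*=A^*\cup\{b\}$. Then
\begin{align}
C(-a,A')\,C^*(-b,A^*)\,\Gamma(A')&=\eta^{\rho_1-a}\,\Gamma(A),\label{G1}\\
C^\natural(a,A')\,C^{*\natural}(b,A^*)&=\omega\,\eta^{2a}.\label{G2}
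\end{align}
\end{lm}

\begin{proof}
Passing from $A'$ to $A$ adds $a-\rho_1$ boxes. It creates the hooks $a-a'$ with $a'\notin A$ and $a'<a$. It removes the hooks $a'-a$ with $a'\in A$ and $a'>a$. These contribute $C^*(-b,A^*)$ and $C(-a,A')$ respectively, which proves \eqref{G1}.

The left side of \eqref{G2} equals $\kappa(a)\kappa^*(b)\,\Pi$, where
\[
\Pi=\prod_{a'\in\pm(\cA\setminus\{a\})}\gamma(a-a').
\]
The product of all $\gamma(j)$ with $0<j<\ell$ is $1$ for odd $\ell$ and $\g(\ell)$ for even $\ell$. For even $n$ we also have the Hasse--Davenport relation
\[
\g(j)\,\g(j+\ell)=(\varpi,2)^{-2j}\,\g(2j)\,\g(\ell)\qquad(\ell\nmid j).
\]

\emph{Type} I. The differences $a-a'$ take each residue modulo $\ell$ once, except $0$, $2a$ and $a+\frac\ell2$. So $\Pi^{-1}=\gamma(2a)\gamma(a+\frac\ell2)$. Since $\kappa(a)=\gamma(a+\frac\ell2)$ and $\kappa^*(b)=\gamma(2a)$, the product is $1$.

\emph{Type} II. Here $\kappa^*=1$. If $a=\frac\ell2$, then $\Pi=1$ and $\kappa(a)=\omega$, while $\eta^\ell=1$. Otherwise the residues $0$ and $2a$ are omitted and $a+\frac\ell2$ occurs twice. The product is then
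\[
\g(2a)\,\g(2a+\ell)/\g(4a)=\omega\,(\varpi,2)^{-4a}.
\]

\emph{Type} III. The omitted residues are $0$, $2a$, $a$ and $a+\frac\ell2$, and $\kappa(a)=\kappa^*(b)=\gamma(2a)$. The product is
\[
\g(4a)\,\g(\ell)/\big(\g(2a)\,\g(2a+\ell)\big)=(\varpi,2)^{4a}.\qedhere
\]
\end{proof}

\subsection{Two identities}
Let $\tau$ be the action of $\s(d)$ on $\cS$, so that $\tau\xi_c=\eta^{-c}\xi_c$. We apply the rule $\iota[A']=\Gamma(A')[A'^*]$ term by term to the sums in Lemma \ref{L:J}. Let $A_0$ consist of the $r+1$ smallest elements of $\cA$, so that $[A_0]$ is the spherical class. Put
\begin{equation}\label{Z0}
Z^0(s)=\sum_{c\ge0}q^{-c(s+1/2)}\,\xi_c\otimes[\rho^*+ce_1]\ \in\ \cS\otimes\V(\Theta_k^*).
\end{equation}

\begin{prop}\label{P:one}
We have $(\tau\otimes\iota)J_s[A_0]=(1-q^{-\ell(s+s_0)})\,Z^0(s)$.
\end{prop}

\begin{proof}
Lemma \ref{L:rel} gives $[x+\ell e_1]=\omega q^{\ell\nu_1^*}[x]$. By \eqref{num}, the right side is therefore the part of \eqref{Z0} with $0\le c<\ell$.

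Write $c=y+\rho_1$. The vector $x=\rho^*+ce_1$ has first coordinate $\frac\ell2+y$, and its other coordinates form the set $A_0^*$. By Lemma \ref{L:rel}, $[x]=0$ unless $y=\pm a$ with $a\in A_0$. We use the notation of Lemma \ref{L:G} with $A=A_0$. Then $\Gamma(A_0)=C^*(-b,A_0^*)=1$.

If $y=-a$, then $[x]=[A'^*]$ and $e(y,A')=c$. Also $\eta^{-c}C(y,A')\Gamma(A')=1$ by \eqref{G1}. So these terms agree.

If $y=a$, the first coordinate of $x$ is $\ell-b$. Translate it to $-b$ and reflect it to $b$. Lemma \ref{L:rel} gives
\[
[x]=q^{\epsilon/2}\,\omega\,C^{*\natural}(b,A_0^*)^{-1}[A'^*],
\]
where $\epsilon=1$ in type III and $\epsilon=0$ otherwise. On the other side $e(y,A')=c-\epsilon$. By \eqref{flip}, \eqref{G1} and \eqref{G2},
\[
\eta^{-c}C(a,A')\Gamma(A')=\eta^{-2a}C^\natural(a,A')=\omega\,C^{*\natural}(b,A_0^*)^{-1}.\qedhere
\]
\end{proof}

\begin{prop}\label{P:two}
For every $A\subseteq\cA$ with $|A|=r+1$,
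\[
\partial(\tau\otimes\iota)J_{s_0}[A]=(1+q^{-1}+\dots+q^{-2r-1})\,\Gamma(A)\,[A^*].
\]
\end{prop}

\begin{proof}
Let $a$ be the $i$-th smallest element of $A$ and the $j$-th smallest element of $\cA$. Consider the terms $y=\pm a$ of $J_{s_0}[A]$, and put $c=y+\rho_1$. Expand $J[A'^*]$ by Lemma \ref{L:J}. Exactly one of its terms pairs nontrivially with $\xi_c$.

For $y=-a$ it is the term indexed by $-b$, which contains $\xi^*_{-c}$. By \eqref{G1} and \eqref{num} the contribution is $q^{-(e+e^*+c)/2}\Gamma(A)[A^*]$, where
\[
e=r+1-i,\qquad e^*=j-i,\qquad c=r+1-j .
\]
The power of $q$ is $q^{-(r+1-i)}$.

For $y=a$ it is the term indexed by $b$, which contains $\xi^*_{\ell-c}=\omega\xi^*_{-c}$. This includes the case $b=0$. By \eqref{flip} and \eqref{G2}, the factor of absolute value one is again $\Gamma(A)$. The power of $q$ is $q^{\ell\nu_1^*-(e+e^*+c)/2}$, where
\[
e=r+i,\qquad e^*=2k-2-j+i+\delta,\qquad c=2\rho_1-r-1+j .
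\]
Here $\delta=0$ in type II and $\delta=1$ otherwise. In all three types this power is $q^{-(r+i)}$. Summing over $1\le i\le r+1$ gives the result.
\end{proof}

\section{The Mellin transform of $\Theta_k^*$}

In this section $G=G_k^*$ with $k_0<k\le m$. For $z\in\cS_S\otimes\V_S(\Theta_k^*)$ and large $\re s$, put
\[
\mathcal M_S(s,z)=(\ev\otimes\W_k^*)\Big(z\otimes\bigotimes_{v\notin S}Z_v^0(s)\Big).
\]
Such an expression means the limit over finite sets of places. We study it by means of the Rankin--Selberg integral for $G\times\GL_1$ of \cite{Gi,So}, regularized as in \cite{Za}.

\subsection{Unfolding}
Write the quadratic space of $G$ as an orthogonal sum $E\oplus E'$. The space $E'$ has odd dimension, with a standard basis $u_j,\dots,u_{-j}$ in which $u_i$ pairs with $u_{-i}$. The space $E$ contains the isotropic vectors $\epsilon_\pm$ of weights $\pm e_1$.

\begin{itemize}
\item In types I and III, $E=\ang{\epsilon_+,\epsilon_-}$ and $j=k-1$.
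\item In type II, $E=\ang{\epsilon_+,\epsilon_0,\epsilon_-}$ and $j=k-2$. Here $\sigma$ is given by the reflection in $\epsilon_0$.
\end{itemize}

Let $H=\SO(E)$, with Borel subgroup $B_H=T_HN_H$ and $T_H=e_1(\GL_1)$. In types I and III we have $H=T_H$ and $N_H=1$. The element $w$ exchanges $\epsilon_+$ and $\epsilon_-$ up to sign, and acts on $E'$ by a scalar. In type II it lies in $H$.

Identify the Lie algebra of $G$ with $\bigwedge^2(E\oplus E')$, and let $E^+=\ang{u_1,\dots,u_j}$. Let $R$ be generated by $N\cap\SO(E')$ and $\exp(E\wedge E^+)$. The character $\psi$ of the first group extends trivially to $N_HR$. Both $H$ and $w$ normalize $(R,\psi)$. Define the one-parameter groups
\[
X_i=\exp\ang{\epsilon_-\wedge u_i}\quad(1\le i\le j),\qquad Y_i=\exp\ang{\epsilon_+\wedge u_{1-i}}\quad(1\le i\le j+1).
\]
Put $X=X_1\cdots X_j$, $Y=Y_1\cdots Y_j$ and $N^\circ=N_MN_H\exp(\epsilon_+\wedge E^+)Y$. Then $N=N^\circ Y_{j+1}$, and $\psi$ is nontrivial on $Y_{j+1}$.

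For $\theta\in\Theta_k^*$, put
\[
\Phi(g)=\int_{R(F)\backslash R(\A)}\theta(ug)\,\psi^{-1}(u)\,du .
\]
This function is left invariant under $H(F)$ and $w$. For $a\in F$, let $W_a$ be the Fourier coefficient of $\theta$ along $N$, for the character equal to $\psi$ on $N^\circ$ and to $y\mapsto\psi(ay)$ on $Y_{j+1}$.

\begin{lm}\label{L:unf}
The constant term of $\Phi$ along $N_H$ is $\varphi+\Phi_1$, where
\[
\varphi(g)=\int_{X(\A)}W_0(xg)\,dx,\qquad \Phi_1(g)=\sum_{a\ne0}\int_{X(\A)}W_a(xg)\,dx .
\]
Both converge absolutely. The function $\Phi_1(tg)$ decreases rapidly as $|t|\to\infty$ in $T_H(\A)$. The function $\varphi$ has normalized exponent $s_0$ along $T_H$.
\end{lm}

\begin{proof}
The commutator of $X_i$ and $Y_i$ lies in the simple root group of $\SO(E')$ spanned by $u_i\wedge u_{1-i}$, where $\psi$ is nontrivial. Starting from $N_HR$, we exchange $X_i$ for $Y_i$ for $i=1,\dots,j$ in turn. At each step, all the other commutators lie in the kernel of $\psi$. The root exchange lemma \cite[Lemma 7.1]{GRS2} involves only unipotent and rational elements, so it applies to covers \cite[\S2.2]{FG1}. It expresses the constant term as the integral over $X(\A)$ of the $(N^\circ,\psi)$-coefficient. Expanding along $Y_{j+1}$ gives the formula.

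In the Iwasawa decomposition of $x\in X(F_v)$, the torus part $p$ satisfies $|p_1|^{-1}=|p_2\cdots p_{j+1}|=\|(1,x)\|$, and its other coordinates are $1$. So some simple root of $M$ is at least a fixed positive power of $\|(1,x)\|$ at $p$. On $T(\A)$, the function $W_a$ is bounded by a fixed power of the norm times a Schwartz function of the simple roots, those outside $M$ being multiplied by $a$. This gives the convergence and the decay.

By (T3), $W_0$ has normalized exponent $-\nu_1^*$. The modulus characters of $P$, $X$ and $B_H$ shift this by $\frac12$, giving $s_0$.
\end{proof}

\subsection{The pole}
Let $f_s=\bigotimes f_{v,s}$ be a holomorphic section of $\Ind_{B_H}^H(\cS|\cdot|^s)$, and let $\theta=\bigotimes\theta_v$. We take both to be spherical outside $S$. All statements extend linearly to finite sums of such data. For large $\re s$, put
\[
\mathcal I(s)=\int_{T_H(F)N_H(\A)\backslash H(\A)}\Phi_1(g)\,\ev(f_s(g))\,dg .
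\]
The group $T_H(F)$ permutes the terms of $\Phi_1$ simply transitively. Hence
\begin{equation}\label{euler}
\mathcal I(s)=(\ev\otimes\W_k^*)\Big(\bigotimes_vZ_v(s)\Big),\qquad
Z_v(s)=\int_{N_H\backslash H}\int_Xf_{v,s}(g)\otimes[xg\theta_v]\,dx\,dg .
\end{equation}
For $v\notin S$, move $x$ to the right of the torus element. The Iwasawa decomposition above shows that only integral $x$ contribute, so $Z_v(s)=Z_v^0(s)$.

We also define the following local objects:
\begin{gather*}
\varphi_v(g)=\int_X[h_{\theta_v}(xg)]\,dx,\qquad \Lambda_v(\theta_v)=\int_{N_H}\varphi_v(wn)\,dn,\\
D_v=\int_{B_H\backslash H}\beta_v\big(\Lambda_v(g\theta_v),f_{v,s_0}(g)\big)\,dg\ \in\ \V_v(\Theta_{k-1}^*).
\end{gather*}
The first two take values in $\cS_v^*\otimes\V_v(\Theta^*_{k-1})$. The integral over $N_H$ converges because $s_0>0$.

\begin{prop}\label{P:pole}
The function $\mathcal I(s)$ is meromorphic on $\re s>0$. There is a constant $c\ne0$, independent of the data, such that
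\[
\lim_{s\to s_0}\frac{(s-s_0)\,\mathcal I(s)}{\zeta^S(\ell(s+s_0))}=c\cdot\W_{k-1}^*\Big(\bigotimes_{v\in S}D_v\Big).
\]
\end{prop}

\begin{proof}
In types I and III, split the integral at $|t|=1$. For $|t|<1$ write
\[
\Phi_1(t)=\Phi_1(t^ww)+\varphi(t^ww)-\varphi(t).
\]
The terms with $\Phi_1$ give entire functions, and $\varphi(t)$ gives a pole at $-s_0$. The term $\varphi(t^ww)$ gives a simple pole at $s_0$, whose residue is $\W_{k-1}^*(\bigotimes D_v)$ up to a constant from the measures. Here $2\ell s_0=2r+2$, so the zeta factor is finite and nonzero.

In type II, let $\mathsf E(s)$ be the Eisenstein series of $f_s$ on the cover of $H$, and let $\mathsf M(s)$ be the intertwining operator. Let $\varphi^L$ be $\varphi$ cut off to the region where the height $|t|$ exceeds a large number $L$. Put
\[
\Phi^L(g)=\Phi(g)-\sum_{\gamma\in B_H(F)\backslash H(F)}\varphi^L(\gamma g).
\]
By Lemma \ref{L:unf} this function decreases rapidly. Its constant term is $\Phi_1+(\varphi-\varphi^L)-\int_{N_H(\A)}\varphi^L(wn\,\cdot\,)\,dn$. Unfolding $\mathsf E(s)$ gives
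\begin{equation}\label{zag}
\mathcal I(s)=\int_{H(F)\backslash H(\A)}\Phi^L\,\mathsf E(s)-\frac{L^{s+s_0}}{s+s_0}\ang{\varphi,f_s}+\frac{L^{s_0-s}}{s-s_0}\ang{\varphi,\mathsf M(s)f_s}.
\end{equation}
The brackets denote integration over $F^\times\backslash\A^1$ and a maximal compact subgroup $K_H$.

The coroot of $H$ is $2e_1$, and its $n_\alpha$ is $\ell$. By the Gindikin--Karpelevich formula \cite[\S2.2]{Ga},
\begin{equation}\label{gk}
\ang{\varphi,\mathsf M(s)f_s}=\frac{\zeta^S(2\ell s)}{\zeta^S(2\ell s+1)}\ \W_{k-1}^*\Big(\bigotimes_{v\in S}\int_{K_{H,v}}\beta_v(\varphi_v,\mathsf M_v(s)f_{v,s})\Big).
\end{equation}
The local integrals are holomorphic for $\re s>0$. At $s_0$ they equal $D_v$, by Fubini's theorem.

Now $2\ell s_0=2r+1$. If $r>0$, then $\mathsf E(s)$, $\zeta^S(2\ell s)$ and $\zeta^S(\ell(s+s_0))$ are holomorphic at $s_0$. If $r=0$, both zeta functions have a simple pole there, and $\mathsf E(s)$ has at most a simple pole. In either case only the last term of \eqref{zag} contributes to the limit.
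\end{proof}

\subsection{Choice of local data}

\begin{lm}\label{L:loc}
Let $v$ be any finite place.
\begin{enumerate}
\item[(i)] There is $c_v\ne0$ with the following property. For all $\xi\in\cS_v$ and $x\in\V_v(\Theta_k^*)$, one can choose $\theta_v$ and $f_{v,s}$ so that $Z_v(s)=\xi\otimes x$ and $D_v=c_v\,\partial_v(\xi\otimes x)$.
\item[(ii)] The map $\theta_v\mapsto\varphi_v(1)$ is onto $\cS_v^*\otimes\V_v(\Theta_{k-1}^*)$.
\item[(iii)] In types {\rm I} and {\rm III}, $\partial_v$ is surjective.
\end{enumerate}
At a complex place, $Z_v(s)$ is holomorphic for $\re s>0$, and there are data with $Z_v(s_0)D_v\ne0$.
\end{lm}

\begin{proof}
Let $\pi\supseteq\Theta_{k,v}^*$ be the full induced representation in (T3). The map $\Lambda=\Lambda_v$ is defined on all of $\pi$ and is $(N_HR,\psi)$-equivariant.

We use the local form of the root exchange in Lemma \ref{L:unf} (\cite[Lemma 2.2]{GRS1}), which amounts to Fourier inversion on each $Y_i$. For any smooth representation, it says that $\theta\mapsto\theta^\sharp=\int_Xx\theta\,dx$ is an isomorphism from the $(N_HR,\psi)$-coinvariants to the $(N^\circ,\psi)$-coinvariants. Moreover, for dual measures,
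\[
\Lambda(\theta)=\Lambda^\sharp(\theta^\sharp),\qquad\text{where }\ \Lambda^\sharp(\theta)=\int_Y\Lambda(y\theta)\,dy .
\]
The last integral is iterated, with compact support at each step. Since $\varphi_v(1)=[h_{\theta^\sharp}(1)]$, we obtain (ii).

Identify $Y_{j+1}$ with $F_v$. For $\theta_1\in\pi$ put
\[
\theta_{1,i}=\int_{\varpi^{-i}O}\psi^{-1}(y)\,y\theta_1\,dy .
\]
The map $\Lambda^\sharp$ is equivariant for $T_H$. So $y\mapsto\Lambda^\sharp(y\theta_1)$ is invariant under multiplication by an open group of units. Hence $\Lambda^\sharp(\theta_{1,i})$ is constant for large $i$, and the limit factors through $\V_v(\pi)$.

Suppose that $\theta_1$ is supported in $PwU$. The groups $w^{-1}Xw$, $N_H$, $Y$ and $Y_{j+1}$ fill out $U$, so the limit is $J\theta_1$. Such sections span $\V_v(\pi)$. Therefore
\begin{equation}\label{lim}
\Lambda^\sharp(\theta_{1,i})=J\theta_1\qquad\text{for all $\theta_1\in\pi$ and all large $i$.}
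\end{equation}

To prove (i), take $\theta_1\in\Theta_{k,v}^*$ with class $x$ and take $i$ large. Choose $\theta_v$ with $\theta_v^\sharp=\theta_{1,i}$. For $t\in T_H$, the class $[t\theta_{1,i}]$ equals $\mathrm{vol}(\varpi^{-i}O)\,x$ if $\psi((t-1)\varpi^{-i}O)=1$, and vanishes otherwise. Its integral over $T_H$ is thus a fixed positive multiple of $x$.

Let $K'\subseteq H$ be a small compact open subgroup fixing $\theta_v$. Take $f_{v,s}$ supported on $B_HK'$ and equal to a suitable multiple of $\xi$ on $K'$. Then $Z_v(s)=\xi\otimes x$, and \eqref{lim} gives the value of $D_v$.

For (iii), let $l$ be a linear form on $\V_v(\Theta_{k-1}^*)$ which kills the image of $\partial_v$. By \eqref{lim}, $(1\otimes l)\Lambda^\sharp$ kills the vectors $t\theta_{1,i}$ for $\theta_1\in\Theta_{k,v}^*$ and large $i$. In the $(N^\circ,\psi)$-coinvariants, these vectors span the kernel of the map to the $Y_{j+1}$-coinvariants. So $(1\otimes l)\Lambda^\sharp$ factors through the Jacquet module along $U$.

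Its normalized exponent is $-s_0-\frac12$. The exponents of that Jacquet module are among the $\pm\nu_i^*$, which exceed $-\frac12$. Hence $(1\otimes l)\Lambda=0$. Since $\Lambda(\theta_v)=\varphi_v(w)$ in these types, (ii) gives $l=0$.

Finally let $v$ be complex. The exponents of a Whittaker function along $T_H$ are at least $-\nu_1^*$ \cite[\S15.2]{Wa}. Together with the decay in $x$, this shows that $Z_v(s)$ converges absolutely for $\re s>0$, continuously in $f_v$.

Suppose that $Z_v(s_0)$ vanished for all data. Concentrating $f_v$ near $1$, we see that the inner integral over $T_H\times X$ vanishes for all $\theta_v$. Translate $\theta_v$ by $Y_1,\dots,Y_{j+1}$ in turn and apply Fourier inversion. This gives $[\theta_v]=0$ for all $\theta_v$, which is false.

The same argument shows $\varphi_v\ne0$. In type II the operator $\mathsf M_v(s_0)$ is invertible, because $0<2s_0<1$. So $D_v$ does not vanish identically either. Two nonzero bilinear forms are simultaneously nonzero at some point.
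\end{proof}

Combining \eqref{euler}, Proposition \ref{P:pole} and Lemma \ref{L:loc}, we obtain the following.

\begin{thm}\label{T:res}
The function $\mathcal M_S(s,z)/\zeta^S(\ell(s+s_0))$ is meromorphic on $\re s>0$, with at most a simple pole at $s_0$. Its residue there is $c_S\W_{k-1}^*(\partial z)$, where $c_S\ne0$ does not depend on $z$.
\end{thm}

\subsection{Nonvanishing}
For a family $\mathbf B=(B_v)$ of $k$-element subsets of $\cA^*$ at good places, write $[\mathbf B]=\bigotimes[B_v]$. Almost all factors are taken to be spherical.

\begin{prop}\label{P:rank}
Let $k_0\le k\le m$ and $0\ne z\in\V_S(\Theta_k^*)$. There are a place $v\notin S$, a vector $x\in\V_v(\Theta_k^*)$ and a family $\mathbf B$ outside $S\cup\{v\}$ such that $\W_k^*(z\otimes x\otimes[\mathbf B])\ne0$. If $\sigma z=z$, one may take $x$ of the form $[B_v]$.
\end{prop}

\begin{proof}
If $\sigma z=z$, we may replace $x$ by $x+\sigma x$, which is a combination of the $[B_v]$. So it suffices to prove the first statement. We use induction on $k$.

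The case $k=0$ is trivial. For $\SO_2$, the function $t\mapsto|\ev^*(tz)|$ is nonzero and factors through a ray class group. Every class contains some $\varpi_v$ with $v\notin S$, so we may take $x=\xi_1^*$.

Let $k>k_0$, and suppose that all the values vanish. Fix $\xi\in\cS_S$, a place $v\notin S$, and a family $\mathbf B'$ of $(k-1)$-element sets outside $S\cup\{v\}$. We choose local data by Lemma \ref{L:loc}, enlarging $S$ in Proposition \ref{P:pole} to include all places used.

At the places of $S$, choose a sum of data with $\bigotimes Z_u=\xi\otimes z$. At each place $u$ where $[B'_u]$ is not spherical, pick $b\in\cA^*\setminus B'_u$. By Lemma \ref{L:J}, there is $c$ such that $\partial_u(\xi_c\otimes[B'_u\cup\{b\}])$ is a nonzero multiple of $[B'_u]$. Choose data at $u$ with $Z_u=\xi_c\otimes[B'_u\cup\{b\}]$. The unramified factors $Z_u^0(s)$ involve only vectors $[B]$. So \eqref{euler} gives $\mathcal I(s)=0$ for \emph{all} data at $v$. We claim that
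\begin{equation}\label{van}
\W_{k-1}^*\big(\partial(\xi\otimes z)\otimes x'\otimes[\mathbf B']\big)=0\qquad\text{for all }x'\in\V_v(\Theta_{k-1}^*).
\end{equation}

In types I and III the vectors $D_v$ span $\V_v(\Theta^*_{k-1})$, by Lemma \ref{L:loc}(ii). So the claim follows from Proposition \ref{P:pole}.

In type II, take $f_{v,s}=\mathsf M_v(-s)f'_{-s}$ with $f'$ arbitrary. This section is holomorphic for $\re s>0$, and
\[
\mathsf M_v(s)f_{v,s}=\frac{(1-q^{-1-2\ell s})(1-q^{-1+2\ell s})}{(1-q^{-2\ell s})(1-q^{2\ell s})}\,f'_{-s}.
\]
The product of this scalar with $\zeta^S(2\ell s)$ is finite and nonzero at $s_0$, also when $r=0$. So $\mathsf E(s)$ is holomorphic at $s_0$. Take the residue of \eqref{zag} and use \eqref{gk}. This gives \eqref{van} for $x'=\int_{K_{H,v}}\beta_v(\varphi_v,f'_{-s_0})$. These vectors span, again by Lemma \ref{L:loc}(ii).

By induction, \eqref{van} implies $\partial(\xi\otimes z)=0$ for all $\xi$. Hence $Jz=0$, and $z=0$ since $J$ is injective.
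\end{proof}

\begin{prop}\label{P:top}
The space $\V_S(\Theta_m^*)$ has dimension one. It is spanned by a vector $z_0$ with $\W_m^*(z_0)=1$ and $\sigma z_0=z_0$.
\end{prop}

\begin{proof}
At good places $\V_v(\Theta_m^*)$ is spanned by the spherical class. So Proposition \ref{P:rank} says that $\W_m^*$ is injective on $\V_S(\Theta_m^*)$. Since $\W_m^*$ is $\sigma$-invariant, it remains to show that this space is nonzero.

In types I and III, $\W_k^*=0$ implies $\W_{k-1}^*=0$, by Proposition \ref{P:pole} and Lemma \ref{L:loc}. As $\W_0^*=1$, we are done.

In type II we work at an arbitrary finite place. Let $t=(\ell-1)/2$, and write exponents in units of $1/\ell$. Consider the Levi subgroup $\GL_\ell$ of $\SO_{2\ell}$. Since $\ell$ is odd, twisting by $\gamma_\psi\circ\det$ identifies its genuine representations with those of a Kazhdan--Patterson cover of degree $\ell$. Let $\Theta'$ be its theta representation with the single exponent $(-t,\dots,t)$. It is unitary and generic in every residue characteristic \cite[\S I.2 and \S II.2]{KP}. So the representation $\pi$ of the cover of $\SO_{2\ell}$ induced from $\Theta'$ is unitary and generic.

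By the geometric lemma, the exponents of $\pi$ are the shuffles of
\[
(-t,\dots,t-i)\qquad\text{and}\qquad(-t,\dots,-t+i-1),
\]
for even $i$ with $0\le i<\ell$. The exponent $(-t,\dots,t)$ occurs only once. Every irreducible summand of $\pi$ has this exponent, so $\pi$ is irreducible. One of $t$ and $t+1$ is even, so $\pi$ also has the exponent $\mu=(-t,-t,\dots,-1,-1,0)$.

Only one irreducible representation has the exponent $\mu$. Indeed, any such representation embeds in $I(\mu)$. The unitary principal series of the covers of $\GL_2$ are irreducible \cite{KLZ}, so $I(\mu)$ has a unique irreducible subrepresentation by the Langlands classification \cite{BJ}.

The exponent $\mu$ also occurs in the representation induced from $\Theta_m^*$ on $\SO_{\ell+1}$ and the exponents $(-t,\dots,-1)$ on $\GL_1^t$. That representation therefore has $\pi$ as a subquotient, and is generic. By heredity $\Theta_m^*$ is generic.
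\end{proof}

\section{The duality}

\subsection{The Eisenstein series}
Let $r+k=m$ with $k>k_0$. For $y\in\cS_S\otimes\V_S(\Theta_r)$ and large $\re s$, put
\[
\mathcal E_S(s,y)=(\ev\otimes\W_r)\Big(y\otimes\bigotimes_{v\notin S}J_s[A_0]\Big).
\]

Consider the Eisenstein series on $G_{r+1}$ attached to a section $h=\bigotimes h_v$ as in (T2). Only the open cell contributes to its Whittaker coefficient, which is $(\ev\otimes\W_r)(\bigotimes J_s(h_v))$. At finite places of $S$, sections supported in the open cell give any prescribed value of $J_s(h_v)$, constant in $s$. At complex places we fix sections with $J_{s_0}(h_v)\ne0$.

Composing $J_{s_0}^{-1}$ with the quotient map onto $\Theta_{r+1,v}$ gives a surjection
\[
p_v:\cS_v\otimes\V_v(\Theta_r)\to\V_v(\Theta_{r+1}).
\]
At good places $p_v(J_{s_0}[A])=[A]$. By (T2), $\mathcal E_S(s,y)$ is meromorphic, and for some $c'_S\ne0$ we have
\begin{equation}\label{eres}
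\mathrm{Res}_{s=s_0}\ \mathcal E_S(s,y)=c'_S\,\W_{r+1}(p(y)).
\end{equation}

\subsection{Proof of Theorem \ref{T:dual}}
We show by induction on $r$ that \eqref{main} holds with a map $\iota\ne0$ whose image is fixed by $\sigma$, and which is surjective in types I and III. Proposition \ref{P:rank} then shows that the two sides do not vanish identically. For $r=0$ we take $\iota(1)=z_0$, as in Proposition \ref{P:top}.

Assume the statement for $(r,k)$, where $k>k_0$. Let $\Sigma$ be a finite set of places disjoint from $S$, and put $S'=S\cup\Sigma$. Choose $(r+1)$-element sets $A_v\subseteq\cA$ for $v\in\Sigma$. For $y\in\cS_S\otimes\V_S(\Theta_r)$ put
\[
y'=y\otimes\bigotimes_{v\in\Sigma}J_{s_0}[A_v].
\]
The operator $\tau=\s(d)$ is defined at every place, and $\ev\circ\tau=\ev$ because $d\in F^\times$. The induction hypothesis and Proposition \ref{P:one} therefore give the identity of Dirichlet series
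\begin{equation}\label{DS}
\zeta^{S'}(\ell(s+s_0))\ \mathcal E_{S'}(s,y')=\mathcal M_{S'}\big(s,(\tau\otimes\iota)y'\big).
\end{equation}

Divide by the zeta factor and take residues at $s_0$. Put $\tilde\iota=\partial\circ(\tau\otimes\iota)$ at the places of $S$. By \eqref{eres}, Theorem \ref{T:res} and Proposition \ref{P:two},
\begin{equation}\label{step}
\W_{r+1}\Big(p(y)\otimes\bigotimes_{v\in\Sigma}[A_v]\Big)=c(\Sigma)\prod_{v\in\Sigma}\Gamma(A_v)\cdot\W_{k-1}^*\Big(\tilde\iota(y)\otimes\bigotimes_{v\in\Sigma}[A_v^*]\Big).
\end{equation}
The constant $c(\Sigma)\ne0$ does not depend on $y$ or on the $A_v$.

The map $\tilde\iota$ is nonzero, since $\iota\ne0$ and $J$ is injective. Its image is fixed by $\sigma$. In types I and III it is surjective, by Lemma \ref{L:loc}(iii).

By Proposition \ref{P:rank}, the right side of \eqref{step} is nonzero for some $\Sigma_1$ and some data. Taking $A_v=A_0$ outside $\Sigma_1$ shows that $c(\Sigma)=c(\Sigma_1)$ for all $\Sigma\supseteq\Sigma_1$. If $p(y)=0$, then \eqref{step} and Proposition \ref{P:rank} give $\tilde\iota(y)=0$.

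Hence $c(\Sigma_1)\tilde\iota=\iota'\circ p$ for a linear map $\iota':\V_S(\Theta_{r+1})\to\V_S(\Theta_{k-1}^*)$, which has the same image as $\tilde\iota$. With this map, \eqref{step} is \eqref{main} for the pair $(r+1,k-1)$. \qed

\subsection{Proof of Theorem \ref{T:indep}}
Part (i) follows from the nonvanishing in Theorem \ref{T:dual}, and (iii) from Proposition \ref{P:top}.

For (ii), suppose there is a linear relation with coefficients $c_{\bl}$, where $\bl\in\cP(r,k)^\Sigma$. Choose $x$ with $\iota x\ne0$, and let $A_v$ correspond to $\lambda_v$. The vector
\[
z=\iota x\otimes\sum_{\bl}c_{\bl}\bigotimes_{v\in\Sigma}\Gamma(A_v)[A_v^*]
\]
is fixed by $\sigma$. By \eqref{main}, $\W_k^*(z\otimes[\mathbf B])=0$ for every $\mathbf B$. Proposition \ref{P:rank} gives $z=0$. The vectors $[A_v^*]$ are linearly independent, so all $c_{\bl}$ vanish. \qed

\subsection{Examples}

\begin{eg}
Let $n$ be odd and $k=1$. Then $G_1^*=\mathrm{PGL}_2$. The Whittaker coefficients of the theta representation of the $n$-fold cover of $\Sp_{n-3}$ are therefore Gauss sums times Fourier coefficients of Kubota's theta function of degree $n$. The former are defined as residues in $(n-3)/2$ variables, and the latter as residues in one variable. For $n=3$, the identity \eqref{DS} is the one of Patterson recalled in \S1.1.
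\end{eg}

\begin{eg}\label{E:six}
Let $n=2\ell$ with $\ell$ odd, and let $r=1$. Theorem \ref{T:dual} expresses the coefficients at square indices of the theta function of degree $2\ell$ on $\SL_2$ through the theta function on $\SO_{\ell-1}$.

Take $n=6$, so that the second group is $\SO_2$. Enlarge $S$ so that the ring of $S$-integers is principal, and use prime elements $p$ as uniformizers. Let $a$ be a product of distinct such primes. Let $t(a^2)$ be the Whittaker coefficient of the translate by $\s(\alpha^\vee(a))$ outside $S$, normalized by $\delta_B^{-1/2}$. It is the Fourier coefficient of index $a^2$. In our notation,
\[
t(a^2)=\prod_{p\ne p'}(p,p')_p^{-1}\cdot\W_1(x;\bl),
\]
where $p$ and $p'$ run over the primes dividing $a$, and $\lambda_p=(1)$ at these primes.

The right side of \eqref{main} is a sum over signs $c_p=\pm1$. Put $b=\prod p^{c_p}$. The invariance of $\ev^*$ under $\s(b)$ gives
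\[
\ev^*\Big(\iota x\otimes\bigotimes_{p\mid a}\xi^*_{c_p}\Big)=\prod_{p\ne p'}(p,p')_p^{-c_pc_{p'}}\cdot\ev^*\big(\s_S(b)^{-1}\iota x\big).
\]
The normalized cubic Gauss sum modulo $a$ is $G(a)=\prod_p\g_p(-2)\prod_{p\ne p'}(p,p')_p^{-2}$. Collecting the symbols, we find
\[
t(a^2)=\sum_{a_1a_2=a}\Psi(a_1,a_2)\,G(a_1)\,G(a_2),
\]
where $\Psi$ depends only on the classes of $a_1$ and $a_2$ in $F_S^\times/F_S^{\times6}$. This is the relation conjectured in \cite{CFH}, with $\Psi$ accounting for the bad places.
\end{eg}

\end{document}
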